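\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\E{{\mathscr E}}
\def\L{{\mathscr L}}
\def\O{{\mathscr O}}
\def\m{{\mathfrak m}}
\def\fsl{{\mathfrak{sl}}}
\def\cEnd{\mathcal{E}nd}
\def\Fix{\operatorname{Fix}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\PGL{\operatorname{PGL}}
\def\PSL{\operatorname{PSL}}
\def\tr{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}
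\title{The Fixed Schemes of the Generalized Verschiebung}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective curve over a finite field of characteristic $p>2$. Frobenius pullback gives a rational self-map $V$ of the moduli space of stable bundles on $C$, whose fixed scheme governs the mod $p$ representations of $\pi_1(C)$. We determine exactly which germs occur on these fixed schemes: they are the ones defined by $d$ equations in $d$ variables, and all occur in rank $2$. This classifies the mod $p$ deformation rings in the case $\ell=p$ excluded from de Jong's finiteness conjecture. We also show that every birational self-map of a variety over $\overline{\F}_p$ is a restriction of some $V$, and we construct unramified and tame representations with large geometric image.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the fixed points and invariant subvarieties of the generalized Verschiebung. Throughout, $k=\overline{\F}_p$, with $p>2$ unless we say otherwise. Curves are smooth and geometrically connected. Let $C$ be a projective curve of genus at least $2$ over $\F_q$, and let $M^s_r(C)$ be the moduli space of stable bundles of rank $r$ and trivial determinant on $C_k$. Pullback under the $k$-linear $q$-power Frobenius $F$ of $C_k$ defines
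$$V:M^s_r(C)\dashrightarrow M^s_r(C),$$
the composite of $\log_pq$ Verschiebung maps.

A principal reason for studying $V$, put forward by Laszlo and Pauly \cite{l-p} and by Osserman \cite{os}, is that its fixed points come from representations $\pi_1(C)\to\SL_r(k)$. De Jong \cite{dj} conjectured that for $\ell\neq p$, every representation of $\pi_1(C)$ over a local field of characteristic $\ell$ has finite geometric image. He proved this in rank $2$; see Gaitsgory \cite{ga} for higher rank. He also showed that the conjecture makes the deformation ring of a geometrically irreducible mod $\ell$ representation, of rank prime to $\ell$ and with fixed determinant, a finite flat complete intersection over $\Z_\ell$. For $\ell=p$ the corresponding rings mod $p$ are the completed local rings of the fixed scheme of $V$, and a curve of fixed points yields infinite geometric image. Laszlo \cite{la} found such a curve. It is therefore natural to ask what takes the place of de Jong's statement when $\ell=p$. We answer this by determining all the possibilities for the local structure of the fixed scheme.

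The statement requires two definitions.

\begin{defn}
The {\bf fixed scheme} $\Fix_r(C)$ is the equalizer of $V$ and the identity, on the open subset of $M^s_r(C)$ where $F^*\E$ is stable. A scheme $Z$ of finite type over $k$ is {\bf balanced} at a closed point $z$ if some neighborhood of $z$ is isomorphic to an open subscheme of $\Spec k[w_1,\dots,w_d]/(f_1,\dots,f_d)$ for some $d\geq0$. We allow some of the $f_i$ to be zero.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
Let $z$ be a closed point of a scheme $Z$ of finite type over $k$. The following are equivalent:
\begin{itemize}
\item[a)] $Z$ is balanced at $z$;
\item[b)] a neighborhood of $z$ is isomorphic to an open subscheme of $\Fix_r(C)$, for some $r$ and some projective curve $C$ over a finite field of characteristic $p$;
\item[c)] the same holds with $r=2$, and with $C$ a cyclic cover of $\P^1$.
\end{itemize}
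\end{thm}

Given $\rho:\pi_1(C)\to\SL_r(k)$ which is irreducible on $\pi_1(C_k)$, with $p\nmid r$, write $R_\rho$ for its universal deformation ring in characteristic $p$ with trivial determinant.

\begin{cor}\label{rings}
\begin{itemize}
\item[(i)] The rings $R_\rho$ are exactly the rings
$$k[[w_1,\dots,w_d]]/(f_1,\dots,f_d),$$
where $d\geq0$ and the $f_i$ are polynomials vanishing at the origin. All of them occur with $r=2$.
\item[(ii)] Every singularity of finite type over $k$ occurs on some $\Fix_2(C)$, up to a smooth factor.
\item[(iii)] Every variety over $k$ is birational to an irreducible component of some $\Fix_2(C)$.
\end{itemize}
\end{cor}

Part (ii) is Murphy's law in the sense of Vakil \cite{va}, over $k$. The same method shows that there is no restriction on the birational dynamics occurring inside $V$.

\begin{thm}\label{universal}
Let $f:Y\dashrightarrow Y$ be a birational self-map of a variety over $k$. There exist a projective curve $C$ over a finite field, and an immersion $\xi$ of a dense open subset of $Y$ into $M_2^s(C)$, such that $V$ is defined on the image of $\xi$ and $V\circ\xi=\xi\circ f$ as rational maps.
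\end{thm}

The simplest cases of the construction give the following representations.

\begin{thm}\label{monodromy}
\begin{itemize}
\item[(i)] For each $m\geq1$ there are a power $q$ of $p$, a projective curve $C$ over $\F_q$, and a continuous homomorphism
$$\pi_1(C)\to\SL_2(\F_q[[t_1,\dots,t_m]])$$
which is surjective on $\pi_1(C_k)$.
\item[(ii)] Let $p$ be any prime, and $U$ any affine hyperbolic curve over a finite field of characteristic $p$. For some $r$, there is a continuous, tamely ramified representation $\pi_1(U)\to\GL_r(\F_p[[t]])$ with infinite geometric image.
\end{itemize}
\end{thm}

Section \ref{s-prelim} contains the easy implication of Theorem \ref{main}, a normal form for balanced germs, and a twisting argument which removes unwanted fixed points. The main calculation is in Section \ref{s-calc}. On a Kummer cover of degree $q-1$, we modify the trivial bundle along $n$ lines, to depths $m_1,\dots,m_n$. Frobenius multiplies these depths by $q$, and the excess can be removed one digit of the $m_i$ at a time. Each digit moves the lines by explicit M\"obius transformations, so by choosing the digits we can prescribe what $V$ does. In Section \ref{s-geom} we locate these bundles in the moduli space and complete the proofs. Appendix \ref{s-reps} recalls the dictionary between bundles and representations, and Appendix \ref{s-fields} proves a lemma on finite fields.

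There are few earlier results on positive-dimensional fixed loci. Laszlo's example is a line of rank $2$ bundles on a curve of genus $2$ in characteristic $2$. Yang \cite{ya} extended it to a family of such curves, by recognizing the line as the locus fixed by the automorphisms of the curve, and we borrow the idea of working inside such a locus. Recently Luo and Xu \cite{l-x} used moduli of $\mathscr D$-elliptic sheaves to find, for every $p$, projective curves over $\F_p$ with geometrically surjective representations onto $\SL_2(\F_{p^e})$ for all $e\geq4$. The families in these papers depend on one parameter. Realization theorems for deformation rings are known for arbitrary profinite groups \cite{do}, \cite{e-m}, and for certain Galois groups of number fields \cite{io}, by different methods. For the degree of the Verschiebung in rank $2$, see \cite{os}, \cite{k-w} and \cite{zh}.

Several of our tools are classical. Our bundles are parabolic bundles in equivariant form, as in Mehta and Seshadri \cite{m-s}. The matrices relating them are Schlesinger transformations, and the induced maps resemble the Yang--Baxter maps of \cite{ve}. We obtain products from inverses by a special case of Hua's identity, and we erase intermediate results as in Bennett's reversible computation \cite{be}.

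\section{Preliminaries on Fixed Schemes}\label{s-prelim}

We first show that the condition in Theorem \ref{main} is necessary.

\begin{prop}\label{necessary}
The scheme $\Fix_r(C)$ is balanced at each of its closed points.
\end{prop}

\begin{proof}
The variety $M^s_r(C)$ is smooth, say of dimension $D$. Locally it is therefore open in the zero scheme of $d-D$ polynomials on some $\A^d$, and its diagonal is locally defined by $D$ functions. Pulling these back under $(\mathrm{id},V)$ and clearing denominators gives $D$ further polynomials, which define $\Fix_r(C)$ near the given point.
\end{proof}

For the converse we will need equations of a special shape. Call a rational function of $w_1,\dots,w_d$ {\bf elementary} at $z\in\A^d(k)$ if it is a $k$-linear combination of $1$, the $w_j$, and functions $1/(w_j-c)$ with $c\in k$ and $c\neq z_j$. Since $p>2$, we have the identities
\begin{equation}\label{hua}
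\frac1w-\frac1{w+1}=\frac1{w^2+w},\qquad ww'=\frac{(w+w')^2-(w-w')^2}{4}.
\end{equation}

\begin{lem}\label{normal-form}
Suppose that $Z$ is balanced at $z$. Then a neighborhood of $z$ may be identified with the scheme $h_1=\dots=h_d=0$ in an open subset of some $\A^d$, in such a way that the $h_i$ are elementary at $z$ and their Jacobian matrix at $z$ is nilpotent.
\end{lem}

\begin{proof}
Start from polynomials $f_i$, equal in number to the variables. By \eqref{hua}, they can be computed by a sequence of affine-linear operations and squarings. In place of squaring $w$ we may form $(w-c)(w-c+1)$, with $c$ chosen to make the result nonzero at $z$. For each operation, adjoin one variable $t$ to hold the result and one equation to define it. The equation is either affine-linear, or
$$\frac1t-\frac1{w-c}+\frac1{w-c+1}=0.$$
This does not change the scheme near $z$, and the $f_i$ become linear. We thus obtain $d$ elementary equations in $d$ variables, for some $d$.

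Let $J$ be their Jacobian matrix at $z$. If $J$ is invertible, then $z$ is a reduced isolated point, and we may take $d=0$ instead. Otherwise, choose a basis $e_1,\dots,e_d$ of $k^d$ whose first $c\geq1$ members span $\ker J$. The vectors $Je_i$ for $i>c$ are independent, so there is an invertible $B$ with $BJe_i=e_{i-1}$ for $i>c$. Then $BJ$ is nilpotent, and we multiply the vector of equations by $B$.
\end{proof}

Our calculations will describe $V$ only on bundles invariant under an automorphism of the curve. The next proposition shows that this is enough, provided we pass to a twist.

\begin{prop}\label{twist}
Let $C$ be a projective curve of genus at least $2$ over $\F_q$, with equation $y^N=f(x)$, where $N=q-1$. Let $\zeta$ generate $\F_q^*$, let $\gamma$ be the automorphism $y\mapsto\zeta y$, and let $M^\gamma\subset M^s_2(C)$ be the fixed scheme of $\gamma^*$. Suppose that $P\in\Fix_2(C)\cap M^\gamma$ is a closed point, and that $dV$ is unipotent on $T_PM^\gamma$. Then there is a curve $C'$ over a finite extension of $\F_q$, with $C'_k\cong C_k$, such that
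$$\Fix_2(C')=\Fix_2(C)\cap M^\gamma$$
as schemes in a neighborhood of $P$.
\end{prop}

\begin{proof}
Let $T$ be the tangent space of $M^s_2(C)$ at $P$. Every element of $k^*$ has finite order prime to $p$, so there is an $e$ prime to $p$ such that $(dV)^e$ has no eigenvalues on $T$ other than $0$ and $1$. Choose $c\in\F_{q^e}$ of norm $c^{(q^e-1)/N}=\zeta$, and let $C'$ be the curve $y^N=cf(x)$ over $\F_{q^e}$. Multiplying $y$ by an $N$th root of $c$ identifies $C_k$ with $C'_k$, and the Frobenius of $C'$ then becomes $\gamma F^e$. Since $\gamma$ is defined over $\F_q$, the maps $\gamma^*$ and $V$ commute. Near $P$, the scheme $Y=\Fix_2(C')$ is the fixed scheme of $\gamma^*V^e$. It contains $\Fix_2(C)\cap M^\gamma$, and it suffices to prove equality after completing at $P$.

On the $\zeta^a$-eigenspace of $\gamma^*$ in $T$, the differential of $\gamma^*V^e$ has eigenvalues in $\{0,\zeta^a\}$. Hence $T_PY\subset T^\gamma=T_PM^\gamma$. Both $\gamma^*$ and $V$ act on $R=\widehat\O_{Y,P}$, where they satisfy $(\gamma^*)^N=1$ and $\gamma^*V^e=1$. They are thus automorphisms of $R$ of order prime to $p$, and they are unipotent on the tangent space. On each $R/\m_R^j$ they are both semisimple and unipotent, so they are trivial. This says that the completion of $Y$ at $P$ is contained in $\Fix_2(C)\cap M^\gamma$.
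\end{proof}

\section{Frobenius Pullback Calculations}\label{s-calc}

We now construct bundles whose Frobenius pullbacks can be computed exactly. We allow $p=2$ until the end of the proof of Theorem \ref{monodromy}~(ii).

Let $X$ be a projective curve over $\F_{q_0}$, with distinct rational points $x_1,\dots,x_n$.

\begin{defn}
A {\bf step} is a triple $(i,j,u)$, where $i\neq j$ and $u\in\F_{q_0}(X)^*$ has divisor $a(x_i-x_j)$ for some $a>0$. We say that the step {\bf involves} $i$ and $j$. A {\bf word} is a finite nonempty sequence of steps.
\end{defn}

Words act on configurations of lines as follows. Let $A$ be an $\F_{q_0}$-algebra and $W=(W_1,\dots,W_n)\in(\P^1)^n(A)$. We regard each $W_i$ as a line in $A^2$, with the coordinate $w$ corresponding to the span of $(w,1)$. A step $(i,j,u)$ is {\bf defined at} $W$ if $A^2=W_i\oplus W_j$. In this case, let $H(c)\in\SL_2$ act by $c$ on $W_i$ and by $c^{-1}$ on $W_j$. The step leaves $W_i$ and $W_j$ alone, and sends
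$$W_l\mapsto H(u(x_l))\,W_l\qquad(l\neq i,j).$$
Performing the steps of a word in order gives a morphism $\Phi$ from an open subscheme of $(\P^1)^n$ to $(\P^1)^n$.

\begin{sit}\label{sit}
We are given a word $(i_s,j_s,u_s)_{1\leq s\leq L}$, where $u_s$ has divisor $a_s(x_{i_s}-x_{j_s})$. We fix a power $Q$ of $q_0$ large enough that
$$\theta:=\frac{\max_sa_s}{Q-1}<\frac14,$$
and we put
$$q=Q^L,\qquad N=q-1,\qquad b_s=a_sQ^{L-s},\qquad m_i=\sum_{s\text{ involving }i}b_s.$$
We choose $f\in\F_{q_0}(X)$ with a simple zero at each $x_i$, and let $C$ be the projective curve $y^N=f$ over $\F_q$. It has a single point $P_i$ over $x_i$, with ramification index $N$ and local parameter $y$.
\end{sit}

Summing a geometric series, we find for $0\leq s\leq L$ that
\begin{equation}\label{bounds}
\sum_{t>s}b_t\leq\theta(Q^{L-s}-1),\qquad m_i\leq\theta N<\frac N4,\qquad\sum_im_i\leq2\theta N<\frac N2.
\end{equation}

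\begin{notn}
Let $A$ be an $\F_q$-algebra, let $W\in(\P^1)^n(A)$, and let $\nu=(\nu_1,\dots,\nu_n)$ be non-negative integers. We write $\E(W,\nu)$ for the bundle on $C_A$ which equals $\O^2$ away from the $P_i$, and which near $P_i$ is the lattice
$$y^{-\nu_i}(W_i\otimes\O)+y^{\nu_i}\O^2.$$
Locally on $\Spec A$ this lattice has a basis $y^{-\nu_i}e,\ y^{\nu_i}e'$, where $e,e'$ is a basis of $A^2$ with $e\in W_i$. Thus $\E(W,\nu)$ has trivial determinant. We set $\E(W)=\E(W,(m_i))$, and we extend $F$ to $C_A$ by the identity on $A$.
\end{notn}

\begin{prop}\label{pullback}
In Situation \ref{sit}, suppose that $\Phi$ is defined at $W$. Let $W^{(s)}$ be the configuration after $s$ steps, and let $H_s$ be the homomorphism $H$ attached to the $s$th step at $W^{(s-1)}$. Then the matrix
$$\tau=H_L(u_L)\,H_{L-1}(u_{L-1}^Q)\cdots H_1(u_1^{Q^{L-1}})$$
defines an isomorphism $F^*\E(W)\to\E(\Phi(W))$.
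\end{prop}

\begin{proof}
Put
$$\nu^{(s)}_i=m_i+N\sum_{t>s,\ t\text{ involving }i}b_t.$$
Then $\nu_i^{(0)}=qm_i$ and $\nu^{(L)}_i=m_i$. Since $F^*y=y^q$, we have $F^*\E(W)=\E(W,\nu^{(0)})$. So it is enough to show that $H_s(v)$, where $v=u_s^{Q^{L-s}}$, carries $\E(W^{(s-1)},\nu^{(s-1)})$ onto $\E(W^{(s)},\nu^{(s)})$. Away from the $P_l$, the function $v$ is a unit and there is nothing to check.

Write $i=i_s$ and $j=j_s$. At $P_i$, a lattice of depth $\nu$ is the direct sum of the lattices spanned by $y^{-\nu}W_i^{(s-1)}$ and $y^{\nu}W_j^{(s-1)}$. Since $v$ has order $Nb_s$ at $P_i$, the matrix $H_s(v)$ replaces $\nu$ by $\nu-Nb_s$, as required. The same argument applies at $P_j$, where $v^{-1}$ has order $Nb_s$.

Now let $l\neq i,j$, and put $\nu=\nu_l^{(s-1)}=\nu_l^{(s)}$. By \eqref{bounds},
$$2\nu\leq2\theta N+2\theta N(Q^{L-s}-1)<NQ^{L-s}.$$
Let $c=u_s(x_l)\in\F_{q_0}^*$. We have $u_s\equiv c\pmod{y^N}$ at $P_l$, and hence $v\equiv c$ modulo $y^{NQ^{L-s}}$. Therefore $H_s(v/c)$ is congruent to the identity modulo $y^{2\nu}$, and preserves the lattice at $P_l$. The remaining factor $H_s(c)$ is constant on $C$, and replaces $W_l^{(s-1)}$ by $W_l^{(s)}$.
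\end{proof}

If $u$ is a $(q_0-1)$st power, then $u(x_l)=1$ for all $l\neq i,j$, and the step $(i,j,u)$ acts as the identity wherever it is defined. We call such a step {\bf idle}. Two idle steps already produce infinite monodromy.

\begin{proof}[Proof of Theorem \ref{monodromy} (ii)]
Inducing from a tame finite \'etale cover preserves both tameness and infinite geometric image. So does restricting scalars from $\F_q[[t]]$ to $\F_p[[t]]$. We may therefore extend the base field and replace $U$ by such a cover. In particular we may assume that $U$ has at least four punctures: use an \'etale cover of the compactification in positive genus, and a Kummer cover branched at two punctures in genus $0$. Thus we may take $U$ to be an open subset of $X\smallsetminus\{x_1,\dots,x_4\}$, with a point $x_0\in U(\F_{q_0})$.

Since the Jacobian of $X$ has finitely many rational points, there are steps $(1,2,u_1)$ and $(3,4,u_2)$. We make them idle by raising $u_1$ and $u_2$ to the power $q_0-1$. Apply Proposition \ref{pullback} to this word, with $A=\F_q[[t]]$ and $W=(\infty,0,1,t)$. The entries of $\tau=H_2(u_2)H_1(u_1^Q)$ are functions on $X_A$, regular away from the $x_i$. By Proposition \ref{katz}, the pair $(\O^2,\tau)$ defines a representation $\rho:\pi_1(U_{\F_q})\to\SL_2(A)$. After pullback to $C$ this pair extends to $(\E(W),\tau)$, so $\rho$ becomes unramified on $C$. As $C\to X$ is tame, so is $\rho$.

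Because $\tau(x_0)=1$, a Frobenius element at $x_0$ has trivial image. The geometric image of $\rho$ is therefore the whole image. For $x\in U(\F_q)$, put $a=u_1(x)^Q$ and $b=u_2(x)$. Then
$$H_1(a)=\begin{bmatrix}a&0\\0&a^{-1}\end{bmatrix},\qquad
H_2(b)=b^{-1}+\frac{b-b^{-1}}{1-t}\begin{bmatrix}1&-t\\1&-t\end{bmatrix},$$
so the trace of Frobenius at $x$ is
$$\tr\tau(x)=ab^{-1}+a^{-1}b+\frac{(a-a^{-1})(b-b^{-1})}{1-t}.$$
The number of $x$ with $a^2=1$ or $b^2=1$ is bounded independently of $Q$. Taking $Q$ large, we find an $x$ for which the trace is not constant, and Frobenius at $x$ has image of infinite order.
\end{proof}

From now on we assume again that $p>2$, and we take $X=\P^1$, with $x_i=\lambda_i\in\F_{q_0}$, $n\geq3$, and $f=\prod_i(x-\lambda_i)$. Our steps will have the form $(i,j,u_{ij}^a)$, where
$$u_{ij}=\frac{x-\lambda_i}{x-\lambda_j}.$$
We consider only configurations with $W_1=\infty$, $W_2=0$ and $W_3=1$, and only words whose steps do not move these three lines. Write $w_l$ for the coordinate of $W_l$.

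\begin{prop}\label{gates}
Given $n$ and a finite field $\F\subset k$, we can choose $q_0$ and the $\lambda_i$ so that, for all distinct $j,l\geq4$, each of the following operations on the single coordinate $w_l$ is induced by a word:
\begin{itemize}
\item[(i)] $w_l\mapsto\varphi(w_l)$, for $\varphi\in\PSL_2(\F)$;
\item[(ii)] $w_l\mapsto w_l+\kappa\varphi(w_j)$, for $\varphi\in\PSL_2(\F)$ and $\kappa\in\F$.
\end{itemize}
The word in (i) is defined everywhere, and the word in (ii) is defined wherever $\varphi(w_j)\neq\infty$.
\end{prop}

\begin{proof}
Choose the $\lambda_i$ by Lemma \ref{address}. Then for any pair of indices and any third index $l$, there is a step involving that pair which moves only $W_l$. Fix $l\geq4$, and for the moment let $j\geq3$ be any index other than $l$. The pairs $(1,2)$ and $(1,j)$ give steps
$$D:w_l\mapsto\alpha w_l,\qquad E:w_l\mapsto w_j+\beta(w_l-w_j),$$
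where $\alpha,\beta\neq1$ and $\F\subset\F_p(\alpha)$. The first is defined everywhere and the second where $w_j\neq\infty$. Both have finite order, so their inverses are given by words. We compute that
$$DED^{-1}E^{-1}:w_l\mapsto w_l+(\alpha-1)(1-\beta)w_j.$$
Consider the set of $\kappa$ for which $w_l\mapsto w_l+\kappa w_j$ lies in the group generated by $D$ and $E$. It is an additive group, and conjugation by $D$ and $E$ shows that it is stable under multiplication by $\alpha$ and $\beta$. It contains a nonzero element of the field $\F_p(\alpha,\beta)$, so it contains that field, and hence $\F$.

This proves (ii) for $\varphi=1$. Taking $j=3$ gives all translations $w_l\mapsto w_l+\kappa$ with $\kappa\in\F$. Exchanging the indices $1$ and $2$ gives in the same way all maps $w_l^{-1}\mapsto w_l^{-1}+\kappa$. These two groups generate $\PSL_2(\F)$, proving (i). The general case of (ii) follows by conjugating with the action of $\varphi$ on $w_j$.
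\end{proof}

\section{Geometry in the Moduli Space}\label{s-geom}

We remain in Situation \ref{sit}, with $X=\P^1$. Call a word {\bf full} if each index is involved in some step, and no index is involved in every step. Let $S\subset\A^{n-3}$ be the open set of configurations in which the $n$ lines are distinct. We can make any word full by appending an idle step for each pair of indices. This does not change $\Phi$ on $\Phi^{-1}(S)$.

By the Hurwitz formula, $2g(C)-2\geq N-3>0$. We define $\gamma$, $\zeta$ and $M^\gamma$ as in Proposition \ref{twist}. The action of $\gamma$ on the entries of $k(C)^2$ preserves $\E(W)$, and its eigenvalues on the fiber at $P_i$ are $\zeta^{\pm m_i}$. For a full word we have $0<4m_i<N$, so
\begin{equation}\label{eigen}
\zeta^{4m_i}\neq1.
\end{equation}

\begin{lem}\label{stable}
If the word is full, then $\E(W)$ is stable for every $W\in S(k)$.
\end{lem}

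\begin{proof}
We first show that a $\gamma$-invariant line subbundle $\L$ has negative degree. By Galois descent, its generic fiber is defined over $k(x)$, and so is given by a map $\phi:\P^1\to\P^1$, of some degree $d\geq0$. The corresponding subbundle of $\O_C^2$ has degree $-Nd$. If $\phi(\lambda_i)\neq W_i$, then passing to $\E(W)$ lowers this degree by $m_i$ at $P_i$. If $\phi(\lambda_i)=W_i$, then the two lines agree to order at least $N>2m_i$ at $P_i$, and the degree rises by $m_i$. Hence
$$\deg\L=-Nd+\sum_i\pm m_i.$$
For $d\geq1$ this is negative by \eqref{bounds}. For $d=0$ at most one sign is positive, as the $W_i$ are distinct, and we have
$$m_i-\sum_{l\neq i}m_l=-2\sum_{s\text{ not involving }i}b_s<0.$$

A maximal destabilizing subbundle would be invariant, so $\E=\E(W)$ is semistable. Suppose that it has line subbundles of degree $0$. These are permuted by $\gamma$ without fixed points, so there are at least two, and $\E=\L\oplus\L'$. If there are exactly two, then $\gamma$ exchanges them and has trace $0$ on the fiber at $P_1$, contrary to \eqref{eigen}. If there is a third, then $\L\cong\L'$, and the subbundles of degree $0$ form the line $\P\Hom(\L,\E)$. Then $\gamma$ acts on this line by a projective transformation, which has a fixed point. This is again a contradiction.
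\end{proof}

\begin{thm}\label{open}
If the word is full, then $W\mapsto\E(W)$ defines an open immersion $\iota:S\to M^\gamma$, and $V\circ\iota=\iota\circ\Phi$ on $S\cap\Phi^{-1}(S)$.
\end{thm}

\begin{proof}
The morphism $\iota$ exists by the lemma, and the last assertion is Proposition \ref{pullback}.

We next show that $\iota$ is injective on $A$-points, for $A=k$ and for $A=k[\epsilon]/(\epsilon^2)$. Let $\psi:\E(W)\to\E(W')$ be an isomorphism. By stability, $\gamma\psi\gamma^{-1}=\chi\psi$ for some $\chi\in A^*$. We have $\chi^N=1$, so $\chi\in k$. Comparing fibers at $P_1$, we see that multiplication by $\chi$ permutes $\{\zeta^{m_1},\zeta^{-m_1}\}$, and \eqref{eigen} forces $\chi=1$. The entries of $\psi$ are therefore rational functions of $x$, regular away from the $\lambda_i$. At $P_i$ they have poles of order at most $2m_i<N$, so they are regular there too. The same holds for $\psi^{-1}$, and hence $\psi\in\GL_2(A)$. Since $m_i>0$, the lattice at $P_i$ determines $W_i$, so $\psi W_i=W'_i$. In particular $\psi$ fixes $\infty$, $0$ and $1$. It is thus a scalar, and $W=W'$.

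The scheme $M^\gamma$ is smooth, because $\gamma$ has order prime to $p$. Its tangent space at $\E=\E(W)$ is
$$H^1(C_k,\cEnd^0(\E))^\gamma=H^1(\P^1_k,\mathscr P),$$
where $\mathscr P$ is the invariant part of the pushforward of $\cEnd^0(\E)$. Since $0<2m_i<N$, the sheaf $\mathscr P$ consists of the sections of $\fsl_2\otimes\O_{\P^1}$ whose value at each $\lambda_i$ preserves $W_i$. It has Euler characteristic $3-n$ and no nonzero global sections, so $h^1(\mathscr P)=n-3=\dim S$. Therefore $\iota$ is \'etale. Being injective on $k$-points, it is an open immersion.
\end{proof}

The main theorem now follows by choosing the right word.

\begin{proof}[Proof of Theorem \ref{main}]
It is clear that c) implies b), and b) implies a) by Proposition \ref{necessary}. Assume a), and let $h=(h_1,\dots,h_d)$ be as in Lemma \ref{normal-form}, with nilpotent Jacobian $J$ at $z$. Near the point $(z,0)$ of $\A^d\times\A^d$, consider the map
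$$\Psi(w,v)=\bigl(w+v+h(w),\ v+h(w)\bigr).$$
Its fixed scheme is defined by $v=0$ and $h(w)=0$, and so is isomorphic to $Z$ near $z$. The characteristic polynomial of $d\Psi$ at $(z,0)$ is
$$\det\begin{bmatrix}T-1-J&-1\\-J&T-1\end{bmatrix}=\det\bigl((T-1)^2-TJ\bigr)=(T-1)^{2d},$$
so $d\Psi$ is unipotent.

Put $n=2d+3$. Conjugating $\Psi$ by a translation, we obtain a map $\Phi$ whose corresponding fixed point $W$ lies in $S$. Now $\Psi$ consists of adding $h(w)$ to $v$, one term at a time, and then adding $v$ to $w$. As the $h_i$ are elementary, $\Phi$ is a composite of operations from Proposition \ref{gates}, for any $\F$ containing the finitely many constants involved. Hence $\Phi$ is induced near $W$ by a word, which we may take to be full. If $d=0$, we use only idle steps.

Let $C$ be the curve attached to this word. By Theorem \ref{open}, the scheme $\Fix_2(C)\cap M^\gamma$ is isomorphic near $P=\iota(W)$ to the fixed scheme of $\Phi$, and $dV$ is unipotent on $T_PM^\gamma$. The twist $C'$ of Proposition \ref{twist} then satisfies c).
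\end{proof}

\begin{proof}[Proof of Corollary \ref{rings}]
Part (i) follows from the theorem and Proposition \ref{deformation}. For (ii), if $Z\subset\A^a$ is defined by $b$ equations, then $Z\times\A^b$ is balanced at every point. For (iii), note that a variety is balanced at any smooth point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Let $K=k(Y)$, and let $g=(g_1,\dots,g_d)$ be coordinates embedding an affine open subset of $Y$ in $\A^d$. On tuples of elements of $K$, we allow the following moves: to one entry, add a constant, a constant multiple of another entry, or a constant multiple of the inverse of another nonzero entry.

Suppose that certain entries generate $K$ over $k$, and that sufficiently many spare entries are zero. We claim that any $\phi\in K$ can be added to any further entry, with all other entries left as they were. Indeed, by \eqref{hua}, a $k$-subspace of $K$ which contains $1$ and is closed under inversion is a subfield. So $\phi$ is obtained from the generators by finitely many affine-linear combinations and inversions. We write the successive results into spare entries, add $\phi$ to the desired entry, and then clear the spare entries in reverse order.

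Both $g$ and $f^*g$ generate $K$. With enough spare entries, we can therefore pass through
$$(g,0)\mapsto(g,f^*g)\mapsto(0,f^*g)\mapsto(f^*g,f^*g)\mapsto(f^*g,0).$$
Let $n-3$ be the total number of entries. Choose $c\in k^{n-3}$ so that $\eta=(g,0,\dots,0)+c$ lies in $S(K)$. Then $f^*\eta\in S(K)$ as well. By Proposition \ref{gates}, the above moves, conjugated by translation by $c$, are induced by a word defined at $\eta$, and we may take this word to be full. It satisfies $\Phi(\eta)=f^*\eta$. On a dense open subset of $Y$, the tuple $\eta$ defines an immersion into $S\cap\Phi^{-1}(S)$, and $\xi=\iota\circ\eta$ has the required properties by Theorem \ref{open}.
\end{proof}

It remains to compute the monodromy for a word of idle steps.

\begin{proof}[Proof of Theorem \ref{monodromy} (i)]
Put $n=m+3$, choose any distinct $\lambda_1,\dots,\lambda_n$ in some $\F_{q_0}$, and take the idle steps $(i,j,u_{ij}^{q_0-1})$ for the pairs
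$$(2,3),\ (2,4),\ \dots,\ (2,n),\ (1,3),$$
in this order. This word is full, $m_1=q_0-1$, and $q\geq q_0^6$. Let $A\cong\F_q[[t_1,\dots,t_m]]$ be the completed local ring of $S_{\F_q}$ at a rational point, with maximal ideal $\m$, and let $W\in S(A)$ be the tautological point. As in the proof of (ii), the matrix $\tau$ defines
$$\rho:\pi_1(\P^1_{\F_q}\smallsetminus\{\lambda_1,\dots,\lambda_n\})\to\SL_2(A),$$
whose pullback to $C$ is unramified and corresponds to $(\E(W),\tau)$. Let $G'$ be the geometric image of $\rho$, and $G$ the image of $\pi_1(C_k)$. Then $G$ is normal in $G'$ with cyclic quotient. We must show that $G=\SL_2(A)$.

Let $\overline G'$ be the reduction of $G'$ modulo $\m$. It is irreducible on $k^2$, by Lemma \ref{stable}. Inertia at $\lambda_i$ acts through the action of $\gamma$ on the fiber at $P_i$, so its image is generated by an element with eigenvalues $\zeta^{\pm m_i}$. This element has nonzero trace, by \eqref{eigen}. If $\overline G'$ normalized a maximal torus, all these elements would therefore lie in the torus. Since $\P^1_k$ is simply connected, so would $\overline G'$, contrary to irreducibility. By Dickson's theorem \cite[II.8.27]{hu}, the image of $\overline G'$ in $\PSL_2(\F_q)$ is then isomorphic to $A_4$, $S_4$ or $A_5$, or to $\PSL_2(\F')$ or $\PGL_2(\F')$ for a subfield $\F'\subset\F_q$. Inertia at $\lambda_1$ gives an element of this image whose order is prime to $p$ and at least
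$$\frac{q-1}{2(q_0-1)}>\sqrt q+1>5.$$
So the image is all of $\PSL_2(\F_q)$. Since $\SL_2(\F_q)$ is perfect, both $G'$ and $G$ surject onto it.

The adjoint representation of $\SL_2(\F_q)$ is absolutely irreducible, and its character $\tr^2-1$ generates $\F_q$. Thus $\fsl_2(\F_q)$ is a simple $\F_p[\SL_2(\F_q)]$-module with endomorphism field $\F_q$. It follows that the image of $G$ in $\SL_2(A/\m^2)$ meets $\fsl_2\otimes\m/\m^2$ in $\fsl_2\otimes I$, for some $\F_q$-subspace $I$. If $I\neq\m/\m^2$, choose a surjection $A\to\F_q[\epsilon]/(\epsilon^2)$ killing $I$. The image of $G$ in $\SL_2(\F_q[\epsilon]/(\epsilon^2))$ then maps isomorphically to $\SL_2(\F_q)$. It is conjugate to the constant subgroup, since $H^1(\SL_2(\F_q),\fsl_2)=0$ for odd $q>5$ \cite[Lem.~2.48]{ddt}. The corresponding first-order deformation of the bundle is thus trivial, which contradicts Theorem \ref{open}. Hence $I=\m/\m^2$. Since $[\fsl_2,\fsl_2]=\fsl_2$, taking commutators shows inductively that $G$ surjects onto every $\SL_2(A/\m^j)$. As $G$ is closed, we are done.
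\end{proof}

\begin{rem}
By the Chebotarev theorem, some $m$ Frobenius traces of this representation form a regular system of parameters of $A$. Sending them to algebraically independent elements of $t\F_q[[t]]$, we obtain a representation $\pi_1(C)\to\SL_2(\F_q[[t]])$ whose Frobenius traces generate a field of transcendence degree at least $m$. For representations coming from Drinfeld modules or $\mathscr D$-elliptic sheaves in a fixed characteristic, these traces lie in a global field.
\end{rem}

Our curves have large genus, but the result has a consequence for every curve of genus $2$.

\begin{cor}
Let $p\geq5$, and let $C_0$ be a hyperelliptic curve of genus at least $2$ over a finite field of characteristic $p$. For every $m$ there are a power $q$ of $p$, a connected finite \'etale cover $D\to C_0$, and a representation $\pi_1(D)\to\SL_2(\F_q[[t_1,\dots,t_m]])$ with open geometric image.
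\end{cor}

\begin{proof}
Bogomolov and Tschinkel \cite[Thm.~1.7]{b-t} show that every projective curve over $k$ is dominated by a finite \'etale cover of $(C_0)_k$. Apply this to the curve of Theorem \ref{monodromy} (i). The maps are defined over a finite field, and a dominant map of curves has open image on fundamental groups.
\end{proof}

Our methods leave the following questions open.

\begin{ques}
Does every projective curve of genus at least $2$ over a finite field have a representation over $\F_p[[t]]$ with infinite geometric image?
\end{ques}

This would follow from the conjecture in \cite{b-t} that the theorem quoted above holds for all curves of genus at least $2$. Theorem \ref{monodromy} (ii) shows that the answer is yes as soon as tame ramification is allowed at a single point.

\begin{ques}
Does Theorem \ref{main} hold for $p=2$, if we allow a rank larger than $2$ in c)?
\end{ques}

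\appendix

\section{Bundles and Representations}\label{s-reps}

We recall here the standard relationship between the Verschiebung and the fundamental group, which goes back to Katz \cite{ka} and to Lange and Stuhler \cite{l-s}; see also \cite[\S2]{ya}. In this appendix $p$ is arbitrary.

\begin{prop}\label{katz}
Let $Y$ be a curve over $\F_q$, and let $A$ be either a finite local $\F_q$-algebra, or an Artin local $k$-algebra with residue field $k$ and the discrete topology. Tensoring a local system with $\O_Y$ over $\F_q$ gives an equivalence between continuous representations of $\pi_1(Y)$ on finite free $A$-modules and pairs $(\E,\tau)$, where $\E$ is a vector bundle on $Y_A$ and $\tau:F^*\E\to\E$ is an isomorphism. It is compatible with pullback, determinants, and change of $A$.
\end{prop}

\begin{proof}
For $A=\F_q$ this is \cite[Prop.~4.1.1]{ka}. By functoriality it extends to objects with an action of a finite algebra $A$. The equivalence is exact and commutes with tensoring by finite $A$-modules, so it matches free modules with vector bundles. An Artin local $k$-algebra as in the statement is the union of its finite $\F_q$-subalgebras, and objects and morphisms on either side are defined over one of these.
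\end{proof}

By passing to the limit, a pair over $A=\F_q[[t_1,\dots,t_m]]$ also defines a representation. The local system of a pair consists of the sections $v$ with $\tau(F^*v)=v$. Thus, at $x\in Y(\F_q)$, arithmetic Frobenius acts as $\tau(x)^{-1}$ after extending scalars to $k$. The bundle $\E\otimes_{\F_q}k$ depends only on the restriction of the representation to $\pi_1(Y_k)$.

If $Y$ is projective and $A=k$, then $\E$ is stable exactly when this restriction is irreducible. Indeed, $\E$ becomes trivial on a finite \'etale Galois cover, and the subbundles of degree $0$ of a trivial bundle are the constant ones. After scaling $\tau$, we see that the closed points of $\Fix_r(C)$ are the bundles attached to geometrically irreducible representations $\rho:\pi_1(C)\to\SL_r(k)$.

\begin{prop}\label{deformation}
Let $\rho$ be such a representation, corresponding to $(\E,\tau)$, and suppose that $p\nmid r$. Then the functor of deformations of $\rho$ with trivial determinant, on Artin local $k$-algebras, is prorepresented by the completed local ring of $\Fix_r(C)$ at $\E$.
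\end{prop}

\begin{proof}
The completed local ring of $M^s_r(C)$ prorepresents the deformations $\E_A$ of $\E$ with trivial determinant; see \cite[\S4.5]{h-l}. Such a deformation is an $A$-point of $\Fix_r(C)$ if and only if $F^*\E_A\cong\E_A$. By stability, the isomorphisms then form a torsor under $A^*$. Raising to the $r$th power is bijective on $1+\m_A$, so exactly one of them lifts $\tau$ and has determinant $1$. Now apply Proposition \ref{katz}.
\end{proof}

\section{A Lemma on Finite Fields}\label{s-fields}

The following lemma provides the steps used in Proposition \ref{gates}, each of which moves only one line. We assume that $p>2$, and write $u_{ij}=(x-\lambda_i)/(x-\lambda_j)$ as before.

\begin{lem}\label{address}
Let $n\geq3$, and let $\F\subset k$ be a finite field. There are a power $q_0$ of $p$ and distinct $\lambda_1,\dots,\lambda_n\in\F_{q_0}$ with the following property. For every triple $(i,j,l)$ of distinct indices, there is an $a>0$ such that:
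\begin{itemize}
\item[(i)] $u_{ij}(\lambda_{l'})^a=1$ for all $l'\neq i,j,l$;
\item[(ii)] $c=u_{ij}(\lambda_l)^a$ satisfies $c^2\neq1$ and $\F\subset\F_p(c^2)$.
\end{itemize}
\end{lem}

\begin{proof}
By Zsigmondy's theorem \cite{zs}, every sufficiently large integer is the order of $p$ modulo some prime. We can therefore attach to the triples $T=(i,j,l)$ distinct odd primes $r_T\neq p$, with $\F\subset\F_p(\mu_{r_T})$. Fix a primitive $r_T$th root of unity $\omega_T$ for each $T$, and let $\F'$ be the field generated by all of them. Let $r_T^{e_T}$ be the exact power of $r_T$ dividing $|\F'|-1$, and put $R=\prod_Tr_T^{e_T}$. For $i<l$, let $\eta_{il}$ be the product of the $\omega_T$ over all triples of the form $(i,j,l)$ or $(l,j,i)$.

Consider the variety over $\F'$, with coordinates $\lambda_i$ and $z_{il}$, defined by
$$\lambda_l-\lambda_i=\eta_{il}z_{il}^R,\qquad z_{il}\neq0\qquad(i<l).$$
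The $\lambda_l-\lambda_i$ are pairwise non-proportional linear forms, so this variety is geometrically irreducible by Kummer theory. By the Lang--Weil estimate \cite{l-w}, it has a point over every sufficiently large finite extension $\F_{q_0}$ of $\F'$. Choose such an extension of degree prime to $R$. Then $r_T^{e_T}$ is also the exact power of $r_T$ dividing $q_0-1$.

Given $T=(i,j,l)$, put $a=(q_0-1)/r_T^{e_T}$. Raising to the $a$th power kills $-1$, all $R$th powers in $\F_{q_0}^*$, and all $\omega_{T'}$ with $T'\neq T$, while $\omega_T^a$ has order $r_T$. Thus the $a$th power of a difference of two of the $\lambda$'s is $1$, except for the pair $\{i,l\}$, where it has order $r_T$. Both assertions follow.
\end{proof}

\end{document}
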